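\documentclass[]{article}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{defi}{Definition}
\newtheorem{rmk}{Remark}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}

\title{Collapsing of Spin 4-Manifolds under a Lower Ricci Bound\\ and Special K\"ahler Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study collapsing sequences of closed spin 4-manifolds with nonzero signature and unit diameter. We assume that the Ricci curvature is bounded below and that the negative part of the scalar curvature tends to zero on average. We show that every 2-dimensional limit is the base of a Jacobian elliptic K3 surface with its integral special K\"ahler metric. Furthermore, we show that the other limits are the unit segment and the flat orbifolds $T^3/\mathbb{Z}_2$. Thus the classification of collapsing limits of hyperk\"ahler K3 surfaces remains valid without special holonomy, the Einstein equation, an upper curvature bound, or a bound on the topology.
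\end{abstract}

\section{Introduction}

By theorems of Lichnerowicz and Hitchin, a closed spin 4-manifold with nonzero signature and nonnegative scalar curvature is a K3 surface with a hyperk\"ahler metric. Write $\mathfrak{M}$ for the set of these metrics with diameter one, and $\mathfrak{M}_k$ for the set of $k$-dimensional spaces in its Gromov--Hausdorff boundary.

The collapsing part of this boundary is understood. Sun--Zhang \cite{SZ} showed that $\mathfrak{M}_1$ contains only the unit segment, that $\mathfrak{M}_3$ is the set of flat orbifolds $T^3/\mathbb{Z}_2$, and that each element of $\mathfrak{M}_2$ is a sphere with a singular special K\"ahler structure (SKS). Ouyang \cite[Theorems 1--3]{Ou} proved their conjecture that this SKS is integral. Using the construction of Chen--Viaclovsky--Zhang \cite{CVZ}, he identified $\mathfrak{M}_2$ with the set of unit-diameter bases of Jacobian elliptic K3 surfaces. The metric on such a base is defined as follows. Let $u$ be a local coordinate and write the holomorphic volume form as $du\wedge\zeta$. If $\Lambda_u\subset\C$ is the period lattice of $\zeta$ on the fiber, then
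\begin{equation}\label{eq-sk}
g=\covol(\Lambda_u)\,|du|^2 .
\end{equation}
Later, Ouyang--Tian \cite{OT} proved the conjecture of Odaka--Oshima \cite{OO} that the periods determine the limit, and Ouyang \cite{Ou2} studied Enriques surfaces.

These classifications start from the $\epsilon$-regularity theorem of Cheeger--Tian. It bounds the curvature outside finitely many small balls, so that the fibrations of Cheeger--Fukaya--Gromov are available. The same is true of Lott's work \cite{Lott} on collapse with $\|\Ric\|_{L^\infty}\to0$ and bounded Euler characteristic. Under two further hypotheses on a 2-dimensional limit, he found a semi-flat K\"ahler geometry over its regular part. For non-collapsing sequences with two-sided Ricci bounds, Kapovitch--Lott \cite{KL} used harmonic spinors to prove a stable version of the Lichnerowicz--Hitchin theorem; see also Ammann--Sprouse \cite{AS}. This suggests the following:

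\begin{question}
Does the classification of collapsing limits persist when the curvature is only bounded from below?
\end{question}

In this paper, $(M_i,g_i)$ is a sequence of closed connected spin 4-manifolds with nonzero signature such that, for a fixed $K\ge0$,
\begin{equation}\label{eq-hyp}
\diam(M_i)=1,\qquad \Ric(g_i)\ge-Kg_i,\qquad \int_{M_i}R^-\,d\mu_i\longrightarrow0 .
\end{equation}
Here $\mu_i$ is the volume measure normalized to mass one, and $R^-=\max(-R,0)$ is the negative part of the scalar curvature. Hyperk\"ahler K3 surfaces of unit diameter satisfy \eqref{eq-hyp}. We assume that $(M_i,g_i,\mu_i)$ converges in the measured Gromov--Hausdorff sense to $(X,d_X,\mu)$. By $d=\dim X$ we mean the dimension of the tangent cone at $\mu$-almost every point \cite{CN}. In Section~\ref{sec-two} we prove our main result:

\begin{thm}\label{thm-two}
If $\dim X=2$, then $X$ is isometric to the base of a Jacobian elliptic K3 surface with the metric \eqref{eq-sk}. In particular, $X$ is a sphere with an integral singular SKS.
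\end{thm}

Section~\ref{sec-three} treats 3-dimensional limits and completes the classification:

\begin{thm}\label{thm-all}
The limits of sequences satisfying \eqref{eq-hyp} and $\vol(M_i)\to0$ are precisely the elements of $\mathfrak{M}_1\cup\mathfrak{M}_2\cup\mathfrak{M}_3$. If $d\ge2$, the limit measure is the normalized Hausdorff measure $\mathcal{H}^d$.
\end{thm}

In particular, $d$ is also the Hausdorff dimension of $X$. By Gromov's compactness theorem, for every $K$ and $\epsilon>0$ there is a $\delta>0$ with the following property. A closed spin 4-manifold with nonzero signature, unit diameter, $\Ric\ge-K$, $\fint R^-\le\delta$ and volume at most $\delta$ is $\epsilon$-close to a hyperk\"ahler K3 surface.

\begin{rmk}
The hypothesis on the signature is needed, since $S^2\times T^2$ collapses to a round sphere. The Ricci bound is also needed: a connected sum of this example and a collapsing K3 surface, along a sufficiently small neck, satisfies all the other hypotheses.
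\end{rmk}

No fibration theorem is available under \eqref{eq-hyp}, and two arguments take its place. In Section~\ref{sec-spinor}, a harmonic spinor gives a pointwise inequality for the heat kernel of $X$, which forces $X$ to be a non-collapsed $\RCD(0,d)$ space when $d\ge2$. In Section~\ref{sec-two}, circle-valued maps on very small balls of $M_i$ give a measurable field of discrete subgroups of $T^*X$. We prove that the Eisenstein series of these subgroups are holomorphic on all of $X$, including its singular points. They are the Weierstrass coefficients of the required K3 surface, so no classification of the singularities of $X$ is needed.

\section{Almost Parallel Spinors}\label{sec-spinor}

We pass to subsequences freely and often omit the index $i$. The space $X$ is $\RCD(-K,4)$, and we use the calculus of \cite{Gigli} on such spaces. Volume doubling and the Poincar\'e and Sobolev inequalities hold uniformly. We also use the following facts about pointed measured convergence under a lower Ricci bound \cite{CC,AH1,AH2}. They are understood locally.

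\begin{enumerate}
\item[(C1)] A sequence bounded in $W^{1,2}$ subconverges strongly in $L^2$ and weakly in $W^{1,2}$. A uniformly bounded sequence with gradients bounded in $L^1$ subconverges strongly in $L^1$.
\item[(C2)] If $f_i\to f$ weakly and $f_i'\to f'$ strongly in $W^{1,2}$, then $\langle\nabla f_i,\nabla f'_i\rangle\to\langle\nabla f,\nabla f'\rangle$ as measures. If both converge strongly, the convergence is strong in $L^1$.
\item[(C3)] Eigenfunctions and heat flows converge. A Lipschitz function on the limit is a uniform and strong $W^{1,2}$ limit of uniformly Lipschitz functions. If it is harmonic on a ball, the approximating functions can be taken harmonic on a smaller ball.
\end{enumerate}

\subsection{Limits of Hyperk\"ahler Triples}

By the index theorem, for a suitable orientation $M_i$ has a harmonic spinor $\psi\in\Gamma(S^+)$ with $\int|\psi|^2d\mu_i=1$. The Dirac operator satisfies $\mathcal{D}^2=\nabla^*\nabla+R/4$. Thus $\Delta|\psi|\ge-K|\psi|$, and Moser iteration bounds $|\psi|$. Also $\int|\nabla\psi|^2\le\frac14\int R^-|\psi|^2$. Together with the Poincar\'e inequality, this gives
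\begin{equation}\label{eq-psi}
|\psi|\le C(K),\qquad \int\big(|\nabla\psi|^2+(|\psi|-1)^2\big)\,d\mu_i\to0 .
\end{equation}

\begin{lem}\label{lem-torus}
$X$ is not homeomorphic to a circle or a torus.
\end{lem}

\begin{proof}
Otherwise $\pi_1(M_i)$ surjects onto $\pi_1(X)$ for large $i$ \cite{SW}, so $M_i$ has a connected triple cover. This cover has diameter at most $6$ and Dirac index at least $3$. Take three $L^2$-orthonormal harmonic sections of $S^+$ on it. Each satisfies \eqref{eq-psi}, so their pointwise Hermitian Gram matrix tends to the identity in $L^2$. This is impossible, since $S^+$ has rank two.
\end{proof}

The bundles $S^\pm$ carry parallel orthogonal complex structures $J_1,J_2,J_3$ which commute with Clifford multiplication and satisfy $J_1J_2=J_3$. Using the real inner product, define 2-forms
\[
\omega_a(v,v')=\langle J_a(v\cdot\psi),\,v'\cdot\psi\rangle,\qquad a=1,2,3 .
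\]
Where $\psi\ne0$, the map $v\mapsto v\cdot\psi/|\psi|$ is an isometry $TM_i\to S^-$. Hence at each such point $|\psi|^{-2}\omega_a$ is isomorphic to the standard triple $\langle I_a\,\cdot\,,\cdot\rangle$ on the quaternions $\mathbb{H}$. Moreover $|\nabla\omega_a|\le C|\nabla\psi|$. We put $I_0=J_0=1$, and we integrate forms using the orientation for which the $\omega_a$ are self-dual.

\begin{defi}
An admissible limit is either $X$, or a pointed measured limit of $(M_i,s_i^{-2}g_i)$ with $s_i\to0$ for which \eqref{eq-psi} holds on average over every ball of fixed radius about the base points, in the rescaled metrics.

A function on an open subset of an admissible limit is regular if it is locally a strong $W^{1,2}$ limit of uniformly Lipschitz functions with Laplacians bounded in $L^2$.
\end{defi}

By a diagonal argument, tangent cones of admissible limits are admissible. Harmonic functions and eigenfunctions are regular. Compactly supported regular functions are dense in $W_0^{1,2}$ of any open set: apply the heat flow to a Lipschitz function for a short time, and compose with a smooth function vanishing near zero.

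\begin{lem}\label{lem-bracket}
An admissible limit $Y$ carries measurable skew endomorphisms $P_1,P_2,P_3$ of its tangent bundle with the following properties, where $\{f,f'\}_a=\langle P_a\nabla f,\nabla f'\rangle$.
\begin{enumerate}
\item If $f_i,f'_i$ are uniformly Lipschitz and converge strongly in $W^{1,2}_{loc}$, then $\omega_a(\nabla f_i,\nabla f'_i)\to\{f,f'\}_a$ strongly in $L^2_{loc}$. If $f,f'$ are regular, then $\{f,f'\}_a\in W^{1,2}_{loc}$.
\item $\int_Y\{f,f'\}_a=0$ if $f,f'\in W^{1,2}_{loc}$ and one of them has compact support.
\item For almost every $x$ there is a linear isometric embedding $T_xY\subset\mathbb{H}$ such that $\langle P_av,v'\rangle=\langle I_av,v'\rangle$ for $v,v'\in T_xY$.
\end{enumerate}
\end{lem}

\begin{proof}
By Bochner's formula, the approximations of a regular function have Hessians bounded in $L^2_{loc}$. So for regular $f,f'$, the functions $\omega_a(\nabla f_i,\nabla f'_i)$ are bounded in $W^{1,2}_{loc}$. By (C1) we may assume that they converge for $f,f'$ in a countable dense family. By \eqref{eq-psi} and (C2), the limit is bilinear and pointwise bounded by $|\nabla f||\nabla f'|$. It is therefore given by a tensor, and (1) follows by approximation.

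For (2), integrate by parts on $M_i$. Since $\omega_a$ is skew, the Hessian term drops out, and what remains is bounded by $C\int|\nabla\psi|$. The general case follows by density.

For (3), take regular functions whose gradients form a basis on a given set of positive measure. Their matrices of inner products and brackets are strong limits of such matrices for bounded tuples of vectors in $\mathbb{H}$. The latter form a closed set.
\end{proof}

\subsection{A Heat Kernel Inequality}

Let $\phi_0=1,\phi_1,\dots$ be orthonormal eigenfunctions of $-\Delta$ on $X$, with eigenvalues $\lambda_k$. The quantities $\lambda_k$, $\|\phi_k\|_\infty$ and $\|\nabla\phi_k\|_\infty$ grow at most polynomially in $k$, and $\lambda_k\ge ck^{1/2}$ \cite{AHPT}. This justifies the termwise calculations below. Put
\[
p_t=\sum_{k\ge0}e^{-\lambda_kt}\phi_k^2,\qquad q_t=\sum_{k\ge1}\lambda_k^{-1}e^{-\lambda_kt}|\nabla\phi_k|^2 .
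\]
Thus $p_t$ is the heat kernel on the diagonal. The next proposition combines Kato's inequality with the cancellation of eigenvalues behind the McKean--Singer formula.

\begin{prop}\label{prop-heat}
$X$ is an $\RCD(0,\infty)$ space, and for every $t>0$,
\[
q_t\le p_t\quad\text{almost everywhere},\qquad \int_X(p_t-q_t)\,d\mu=1 .
\]
\end{prop}

\begin{proof}
The integral identity is immediate. Let $f=(f^0,\dots,f^3)$ be finite linear combinations of eigenfunctions, and set $Df=\sum_aI_a\nabla f^a\in\mathbb{H}$, using Lemma~\ref{lem-bracket}(3). The cross terms in $|Df|^2$ are brackets, so $\int|Df|^2=\sum_a\int|\nabla f^a|^2$.

\medskip
\textbf{Claim:} $|De^{t\Delta}f|\le e^{t\Delta}|Df|$.
\medskip

Let $\phi$ be a normalized eigenfunction on $M_i$ with bounded eigenvalue $\lambda$. Then $\mathcal{D}(\phi\psi)=\nabla\phi\cdot\psi$, and $(\mathcal{D}^2-\lambda)(\phi\psi)=-2\nabla_{\nabla\phi}\psi\to0$ in $L^2$. By the spectral theorem,
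\[
\big\|(e^{-t\mathcal{D}^2}-e^{-t\lambda})(\nabla\phi\cdot\psi)\big\|_{L^2}\to0 .
\]
Approximate $f$ by combinations $f_i$ of eigenfunctions, and put $\sigma_t=\sum_aJ_a(\nabla e^{t\Delta}f_i^a\cdot\psi)$. Then $\sigma_t-e^{-t\mathcal{D}^2}\sigma_0\to0$ and $|\sigma_t|\to|De^{t\Delta}f|$ in $L^2$. By Kato's inequality, $v=|e^{-t\mathcal{D}^2}\sigma_0|$ satisfies $(\partial_t-\Delta)v\le\frac14R^-v\le Kv$. Hence $v$ is bounded on finite time intervals, and
\[
v\le e^{t\Delta}|\sigma_0|+C\int_0^te^{s\Delta}R^-\,ds .
\]
The last term tends to zero in $L^1$, which proves the claim.

Taking $f=(f^0,0,0,0)$ gives the Bakry--\'Emery estimate with constant zero, so $X$ is $\RCD(0,\infty)$ \cite{AGS}.

For fixed $t$, the claim at time $t/2$ holds at almost every $x$ for all $f$ simultaneously, since it suffices to test rational coefficients. Fix such an $x$, a unit vector $\xi\in\mathbb{H}$ and an integer $n$. Take
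\[
f^a=\sum_{k=1}^n\frac{e^{-\lambda_kt/2}}{\lambda_k}\langle I_a\nabla\phi_k(x),\xi\rangle\,\phi_k,\qquad q=\sum_{k=1}^n\frac{e^{-\lambda_kt}}{\lambda_k}|\nabla\phi_k(x)|^2 .
\]
Since $\sum_{a=0}^3\langle I_av,\xi\rangle^2=|v|^2$, we have $\int|Df|^2=q=\langle De^{t\Delta/2}f(x),\xi\rangle$. The claim and the Cauchy--Schwarz inequality give $q\le p_t(x)^{1/2}q^{1/2}$. Now let $n\to\infty$.
\end{proof}

\subsection{The Limit Measure}

We adapt a method of Honda \cite{Honda}, which uses the heat kernel embeddings of B\'erard--Besson--Gallot. Proposition~\ref{prop-heat} replaces the lower bound on the measure of balls that is assumed there.

\begin{prop}\label{prop-nc}
If $d\ge2$, then $X$ is an $\RCD(0,d)$ space and $\mu$ is a constant multiple of $\mathcal{H}^d$.
\end{prop}

\begin{proof}
For $0<t<1/2$ define
\[
G_t=\sum_{k\ge1}\frac{e^{-\lambda_kt}}{\lambda_k}\phi_k^2,\qquad T_t=\sum_{k\ge1}\frac{e^{-\lambda_kt}}{\lambda_k^2}\,d\phi_k\otimes d\phi_k,\qquad Q_t=\tr T_t .
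\]
Since $G_t-Q_t=\int_t^1(p_s-q_s-1)\,ds+G_1-Q_1$, Proposition~\ref{prop-heat} gives
\begin{equation}\label{eq-GQ}
Q_t\le G_t+C,\qquad\|G_t-Q_t\|_{L^1}\le C .
\end{equation}
It also shows that $\nu=-\Delta G_t=2(p_t-q_t)-2$ satisfies $\|\nu\|_{L^1}\le4$. The heat kernel at time $s\le1$ is at most $Cs^{-2}$. Thus $\|\nu\|_{L^\infty}\le Ct^{-2}$, and $\langle e^{s\Delta}\nu,\nu\rangle\le C\min(s^{-2},t^{-2})$ for $s\le1$. This quantity decays exponentially for $s\ge1$. Writing $\bar G_t$ for the mean of $G_t$, we get
\begin{equation}\label{eq-G}
\|G_t-\bar G_t\|_{L^2}^2=\int_0^\infty s\,\langle e^{s\Delta}\nu,\nu\rangle\,ds\le C\log(1/t).
\end{equation}

By \cite[Theorem 4.1]{AHT}, the limit $\rho(x)=\lim_{r\to0}r^{-d}\mu(B_r(x))$ exists in $(0,\infty)$ almost everywhere. Let $g_s=\sum e^{-2\lambda_ks}d\phi_k\otimes d\phi_k$. By \cite[Theorem 5.10]{AHPT}, the tensors $s\,\mu(B_{\sqrt s}(\cdot))\,g_s$ are uniformly bounded and converge in $L^2$, as $s\to0$, to a positive constant times the metric $g$ of $X$. We have $T_t=\int_t^\infty(s-t)\,g_{s/2}\,ds$. Since $d\ge2$,
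\[
\ell(t):=\int_t^1(s-t)\,s^{-1-d/2}\,ds\ge c\log(1/t).
\]
Consider the sets on which $r^{-d}\mu(B_r(x))$ is bounded below uniformly in $r\le1$. They exhaust $X$ up to measure zero, and on each of them $T_t/\ell(t)\to c_d\,\rho^{-1}g$ in $L^1$, with $c_d>0$.

By \eqref{eq-GQ} and \eqref{eq-G}, $(Q_t-\bar G_t)/\ell(t)\to0$ in $L^1$. Hence $\rho$ is constant and $\bar G_t/\ell(t)$ converges. Since $|T_t|\le Q_t\le G_t+C$, the tensors $T_t/\ell(t)$ are bounded in $L^2$. So they converge weakly to a positive multiple of $g$.

Let $V=\xi\nabla f$, where $\xi$ is Lipschitz and $f$ is an eigenfunction. Integrating by parts twice gives
\[
\int\langle d\phi_k\otimes d\phi_k,\nabla V\rangle=\frac12\int\big(|\nabla\phi_k|^2-\lambda_k\phi_k^2\big)\dv V .
\]
Therefore $\int\langle T_t,\nabla V\rangle=\frac12\int(Q_t-G_t)\dv V$, which is bounded by \eqref{eq-GQ}. Dividing by $\ell(t)$ and letting $t\to0$ gives $\int\tr\nabla V=0$. This says that $\tr\Hess f=\Delta f$, and the identity extends to the domain of $\Delta$.

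The Bochner inequality with Hessian term on the $\RCD(0,\infty)$ space $X$ \cite{Gigli} now gives
\[
\tfrac12\Delta|\nabla f|^2\ge\tfrac1d(\Delta f)^2+\langle\nabla f,\nabla\Delta f\rangle .
\]
So $X$ is $\RCD(0,d)$ \cite{EKS}. On a compact $\RCD(0,d)$ space of dimension $d$, the measure is a multiple of $\mathcal{H}^d$ \cite[Corollary 1.3]{Honda}.
\end{proof}

\section{Structures of 2-Dimensional Limit Spaces}\label{sec-two}

In this section $d=2$. By Proposition~\ref{prop-nc} and Lytchak--Stadler \cite{LS}, $X$ is an Alexandrov surface of nonnegative curvature. By Reshetnyak's theory \cite{Res,Tro}, its interior has conformal coordinates $u$ in which
\[
g=e^{2w}|du|^2,\qquad\kappa:=-\Delta_0w\ge0 .
\]
The subscript $0$ refers to the Euclidean metric of the chart, and $\kappa$ is the curvature measure. The area has density $e^{2w}$, and the energy of a function is its Euclidean Dirichlet integral. Being superharmonic, $w$ is locally bounded below, and $\nabla_0w\in L^p_{loc}$ for $p<2$.

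\subsection{Complex Structure}

\begin{lem}\label{lem-complex}
$X$ is a Riemann surface biholomorphic to $\mathbb{P}^1$. After a constant rotation of the triple, $P_1$ is its complex structure and $P_2=P_3=0$.
\end{lem}

\begin{proof}
In an oriented chart, Lemma~\ref{lem-bracket}(3) gives $\{f,f'\}_a\,d\mathcal{H}^2=n_a\,df\wedge df'$ with $\sum n_a^2=1$. By Lemma~\ref{lem-bracket}(2), the vector $n$ is locally constant.

If $X$ had a boundary, some tangent cone would be a half-plane. The same argument shows that $n$ is constant there. Then Stokes' theorem contradicts Lemma~\ref{lem-bracket}(2) for suitable functions not vanishing on the boundary line.

So $X$ is closed. Reversing a chart changes $n$ to $-n$. Hence the charts with a given value of $n$ orient $X$, and we rotate this value to $(1,0,0)$. By the Gauss--Bonnet formula and Lemma~\ref{lem-torus}, $X$ is a sphere.
\end{proof}

\subsection{Discrete Subgroups of $\C$}

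Let $\mathcal{S}$ be the space of discrete subgroups $\Lambda\subset\C$, of any rank, with the Chabauty topology. Let $\sys\Lambda$ be the length of a shortest nonzero element. We put $\sys\{0\}=\infty$, and $\covol\Lambda=\infty$ if the rank is less than two. The one-point compactification $\mathcal{S}^+=\mathcal{S}\cup\{*\}$ is metrizable, and $\Lambda\to*$ exactly when $\sys\Lambda\to0$.

\begin{defi}
A test function on $\mathcal{S}^+$ is a function of the form
\[
\Phi(\Lambda)=\prod_{z\in\Lambda\setminus0}f(z)\cdot\sum_{z\in\Lambda}f_1(z),\qquad\Phi(*)=0 .
\]
Here $f_1\in C_c^\infty(\C)$, and $f\in C^\infty(\C)$ equals $0$ near the origin and $1$ near infinity. For a real linear map $B\colon\C\to\C$, put $\dot\Phi(\Lambda)[B]=\frac{d}{dt}\big|_{t=0}\Phi((1+tB)\Lambda)$.
\end{defi}

Only boundedly many elements of $\Lambda$ affect $\Phi$. Both $\Phi$ and $\dot\Phi$ are continuous and vanish near $*$, and countably many test functions separate the points of $\mathcal{S}^+$.

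Fix a smooth nondecreasing function $\eta$ with $\eta=0$ on $(-\infty,1]$ and $\eta=1$ on $[2,\infty)$. Taking $f_1$ supported near zero, we see that
\[
\Phi_t(\Lambda)=\prod_{z\in\Lambda\setminus0}\eta(e^{-t}|z|)
\]
is a test function. It equals $0$ if $\sys\Lambda\le e^t$ and $1$ if $\sys\Lambda\ge2e^t$, and
\begin{equation}\label{eq-phit}
|\dot\Phi_t(\Lambda)[B]|\le C|B|\,\mathbf{1}_{\{e^t\le\sys\Lambda\le2e^t\}} .
\end{equation}

\subsection{Local Models}

We magnify $M_i$ at the scale where the collapsed directions first become visible, in the spirit of Kapovitch--Wilking \cite{KW}.

On a product $\R^2\times F$, a ball of radius $r$ has measure $\pi\int_F(r^2-d_F(o,\cdot)^2)_+$. The ratio of the measures of $B_2$ and $B_1$ therefore equals $4$ if $F$ is a point, and is larger otherwise. Normalized pointed noncompact $\RCD(0,2)$ spaces form a compact family. So there is a $c_0\in(0,1)$ such that the ratio is at least $4+2c_0$ for every such $F$. Now consider the continuous function
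\[
\mathcal{V}_i(r)=\int_{M_i}\frac{\mu_i(B_{2r}(x))}{\mu_i(B_r(x))}\,d\mu_i(x).
\]
It tends to $16$ as $r\to0$, whereas $\lim_{r\to0}\lim_{i\to\infty}\mathcal{V}_i(r)=4$. Hence we can choose $r=r_i\to0$ with
\begin{equation}\label{eq-scale}
\mathcal{V}_i(r_i)=4+c_0 .
\end{equation}
Fix a maximal $r$-separated set $\{x_j\}\subset M_i$.

Let $u$ be a holomorphic coordinate near a closed ball $\bar U\subset X$. It is harmonic, so (C3) gives harmonic approximations on $M_i$, which we also call $u$. We work over $U$, and we fix a small $\alpha>0$. Constants may depend on $u$ and $\alpha$ unless we say otherwise. On $M_i$ put $\Omega=\omega_2+\ii\omega_3$ and
\begin{gather*}
h=\tfrac12\langle\nabla u,\nabla\bar u\rangle,\qquad\zeta=\frac{\iota_{\nabla\bar u}\Omega}{2\max(h,\alpha/4)},\\
\delta=\big||\psi|-1\big|+|du\wedge\Omega|,\qquad m=|\nabla^2u|+|\nabla\psi| .
\end{gather*}
Then $h,\zeta,\delta$ are bounded, and $h\to e^{-2w}$ in $L^2$. By Lemmas~\ref{lem-bracket} and~\ref{lem-complex}, $du$ is asymptotically of type $(1,0)$ for $\omega_1$, so $\delta\to0$ in $L^2$. Moreover
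\begin{equation}\label{eq-m}
|\nabla h|+|\nabla\zeta|+|\nabla\delta|\le Cm,\qquad\int m^2\,d\mu_i\le C .
\end{equation}
Contracting $du\wedge\Omega$ with $\nabla\bar u/2h$ gives
\begin{equation}\label{eq-omega}
|\Omega-du\wedge\zeta|\le C\delta\quad\text{on }\{h\ge\alpha/4\}.
\end{equation}
At a point of this set where $\delta=0$, the metric is $h^{-1}|du|^2+h|\zeta|^2$, and
\begin{equation}\label{eq-normal}
\omega_1=\tfrac{\ii}{2}\big(h^{-1}du\wedge d\bar u+h\,\zeta\wedge\bar\zeta\big).
\end{equation}

Choose $\varepsilon=\varepsilon_i\to0$ so slowly that $\varepsilon^{-3}r\to0$ and $\varepsilon^{-2}\|\delta\|_{L^2}\to0$. Define the cutoff
\[
\beta=\eta(h/\alpha)\,\big(1-\eta(\delta/\varepsilon)\big).
\]
By \eqref{eq-m} and Chebyshev's inequality, $\eta(\delta/\varepsilon)\to0$ in $W^{1,1}$.

Let $L_i=\varepsilon^{-1/10}$ and $B_j^*=B_{L_ir}(x_j)$. Call the index $j$ \emph{good} if
\[
r^2\fint_{B_j^*}m^2\le\varepsilon,\qquad h_j:=\fint_{B_j^*}h\ge\frac\alpha2,\qquad\fint_{B_j^*}\delta\le3\varepsilon .
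\]
If $j$ is not good, the Poincar\'e and Chebyshev inequalities give
\[
\mu_i\big(B_j^*\cap\{\beta\ne0\}\big)\le C\varepsilon^{-2}L_i^2r^2\int_{B_j^*}m^2\,d\mu_i .
\]
The balls $B^*_j$ overlap at most $CL_i^4$ times. So the union $Z$ of those that are not good satisfies
\begin{equation}\label{eq-bad}
\mu_i\big(Z\cap\{\beta\ne0\}\big)\le C\varepsilon^{-3}r^2=o(r).
\end{equation}

\begin{lem}\label{lem-model}
For any sequence of good indices, a subsequence of $(M_i,r^{-2}g_i,x_j)$ converges to a product $Y=\C\times F$. Here $(u-u(x_j))/r$ converges to the projection, $h_j\to h_\infty$, and the metric on $\C$ is $h_\infty^{-1}$ times the standard one.

If $F$ is compact, there is a subgroup $\Lambda(Y)\in\mathcal{S}$ with the following properties.
\begin{enumerate}
\item $F$ is a flat torus of dimension $\operatorname{rank}\Lambda(Y)$, whose characters are indexed by $\Lambda(Y)$. Its diameter is comparable to $1/\sys\Lambda(Y)$, and $\mathcal{H}^2(F)=4\pi^2/(h_\infty\covol\Lambda(Y))$.
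\item For each fixed $L$, the character indexed by $z$ is a uniform limit of Lipschitz maps $\chi\colon B_{Lr}(x_j)\to S^1$ whose closed forms $\theta=r\,d\arg\chi$ satisfy
\begin{equation}\label{eq-theta}
|\theta|\le C,\qquad\fint_{B_{Lr}(x_j)}\big|\theta-h_j\operatorname{Im}(z\bar\zeta)\big|^2\to0 .
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
On $B_{Lr}(x_j)$, the averages of $r^2m^2$, $\delta$ and $|h-h_j|^2$ are at most $CL_i^6\varepsilon\to0$. So $Y$ is admissible, and the rescaled $u$ is asymptotically a splitting map. This gives $Y=\C\times F$ with a product measure, where $F$ is a point or an $\RCD(0,2)$ space.

Let $E_1,\dots,E_4$ be dual to the real and imaginary parts of $h_j^{-1/2}du$ and $h_j^{1/2}\zeta$, rescaled along with the metric. These fields are bounded, and they are asymptotically orthonormal and parallel in $L^2$. As in Lemma~\ref{lem-bracket}, they converge to skew-adjoint derivations $\partial_1,\dots,\partial_4$ on $Y$, which send regular functions into $W^{1,2}_{loc}$. The first two are the derivatives along $\C$. Since $[E_a,E_b]\to0$ in $L^2$, we have
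\[
|\nabla f|^2=\sum_b(\partial_bf)^2,\qquad\int(\partial_af\,\partial_bf'-\partial_bf\,\partial_af')=0
\]
when $f'$ has compact support. In particular, the derivations commute on regular functions.

Let $F$ be compact, and let $f$ be an eigenfunction of $F$ with eigenvalue $\lambda$. It is regular on $Y$, because $e^{\sqrt\lambda x}f$ is harmonic for a unit linear function $x$ on $\C$. By commutation, $\partial_3f$ and $\partial_4f$ are functions on $F$. For a second eigenfunction $f'$ and $a=3,4$,
\[
\int_F\langle\nabla\partial_af,\nabla f'\rangle=\sum_b\int_F\partial_a\partial_bf\,\partial_bf'=-\int_F\langle\nabla f,\nabla\partial_af'\rangle .
\]
This reads $(\lambda'-\lambda)\int f'\partial_af=0$. So $\partial_3,\partial_4$ act on each eigenspace as commuting skew operators. Hence $L^2(F,\C)$ has a basis of eigenfunctions $\chi$ with
\[
\partial_3\chi=\ii k_3\chi,\qquad\partial_4\chi=\ii k_4\chi,\qquad k\in\R^2 .
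\]
Any nonzero solution of these equations has constant modulus and is an eigenfunction with eigenvalue $|k|^2$. If we normalize it to equal $1$ at the base point, it is determined by $k$. Products and conjugates of solutions are solutions, so the vectors $k$ form a discrete subgroup of $\R^2$.

Evaluation maps $F$ continuously to the dual torus of this subgroup. The map is injective because eigenfunctions separate points. By orthogonality it sends the measure to Haar measure, so it is surjective. It preserves the Dirichlet form, so it is an isometry.

Finally, define $z$ by $k_3\operatorname{Re}\zeta+k_4\operatorname{Im}\zeta=h_\infty^{1/2}\operatorname{Im}(z\bar\zeta)$, and let $\Lambda(Y)$ be the set of these $z$. The map $k\mapsto z$ is a similarity with ratio $h_\infty^{-1/2}$, which proves (1). For (2), approximate the character by (C3) and divide by the modulus.
\end{proof}

We call these limits \emph{models}, and we put $\Lambda(Y)=*$ if $F$ is noncompact. Embed all the rescaled pointed manifolds in one proper metric space. Then convergence of the spaces and measures, together with $h_j$, $u$, and weak convergence of the derivations $E_b$, is metrizable. The subgroup $\Lambda(Y)$ depends continuously on the model. For noncompact $F$ this follows from the diameter estimate. For compact $F$ it follows from convergence of eigenfunctions.

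By Lemma~\ref{lem-model}, we can attach to every good $j$ a model $Y_j$ whose distance from the rescaled data at $x_j$ tends to zero uniformly in $j$. Put $\Lambda_j=\Lambda(Y_j)$. Good centers at distance $O(r)$ have the same limits up to the base point, so their subgroups are $o(1)$-close in $\mathcal{S}^+$.

Let $\Lambda^{(i)}$ be the function equal to $\Lambda_j$ on the Voronoi cell of each good $x_j$, and to $*$ elsewhere.

\subsection{Variation of Periods}

The models determine $\Lambda_j$ only up to $o(1)$. To differentiate it we need an accuracy of $o(r)$, which we obtain by writing its elements as integrals of forms. Let $\kappa^{ac}$ be the density of the absolutely continuous part of $\kappa$, and put $b=(\kappa^{ac}+e^{2w})^{1/2}\in L^2_{loc}$.

\begin{prop}\label{prop-var}
After taking a subsequence, $\Lambda^{(i)}$ converges in measure on $\{e^{-2w}>2\alpha\}$ to a measurable map $\Lambda\colon U\to\mathcal{S}^+$ independent of $\alpha$. There is a measurable field $\Gamma$ of real linear maps of $\C$ such that the following hold.
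\begin{enumerate}
\item For every test function, $\Phi(\Lambda)\in W^{1,1}_{loc}$. Its derivative in the direction $v\in\C$ is $\dot\Phi(\Lambda)[v\Gamma]$.
\item $|\Gamma|\le C_K(|\nabla_0w|+b)$, where $C_K$ depends only on $K$.
\item Let $a=4\pi^2e^{2w}/\covol\Lambda$ where $\Lambda\ne*$. Then, as distributions,
\[
d\big(\arctan(a)\,\Phi(\Lambda)\big)=\arctan(a)\,d\Phi(\Lambda).
\]
\end{enumerate}
\end{prop}

\begin{proof}
Fix $\Phi$. Choose $c,c'>0$ such that $f=0$ on $\{|z|\le3c\}$, while $f=1$ and $f_1=0$ on $\{|z|\ge c'-1\}$. Call a good index \emph{active} if $\Lambda_j\ne*$ and $\sys\Lambda_j\ge c$. The models of active indices have factors $F$ of bounded diameter.

\medskip
\textbf{Step 1: Period integrals.} Let $\varphi\ge0$ be a smooth function on $\C$ with integral one, supported in the unit disk. Put
\[
\varphi_y=r^{-2}\varphi\big((u-y)/r\big),\qquad\upsilon=\tfrac\ii2\,du\wedge d\bar u .
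\]
There is a fixed large $L$ such that, for $j$ active and $y\in u(B_{2r}(x_j))$, the support of $\varphi_y$ in $B_{Lr}(x_j)$ lies in $B_{Lr/2}(x_j)$. The integrals in this step are over $B_{Lr}(x_j)$. Let $m_j$ and $n_j$ be the root mean squares of $m$ and $|\nabla\psi|$ on this ball. By bounded overlap,
\begin{equation}\label{eq-sum}
\sum_j\mu_i(B_{2r}(x_j))\,m_j^2\le C,\qquad\sum_j\mu_i(B_{2r}(x_j))\,n_j^2\to0 .
\end{equation}
For $z\in\Lambda_j$ with $|z|\le c'$, choose $\theta$ as in Lemma~\ref{lem-model}, with $\theta=0$ for $z=0$. Define
\[
A(y)=\int\varphi_y\,\omega_1\wedge\upsilon,\qquad\hat z(y)=\frac1{A(y)}\int\varphi_y\,\theta\wedge\zeta\wedge\upsilon .
\]
By \eqref{eq-normal} and \eqref{eq-theta}, uniformly in $j$,
\begin{equation}\label{eq-zero}
A=(h_j+o(1))\int\varphi_y\,d\!\vol,\qquad\hat z=z+o(1).
\end{equation}
The unnormalized volumes of the rescaled balls converge to $\mathcal{H}^4$ of the limit, also when this is zero \cite{CC}. Hence
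\begin{equation}\label{eq-area}
r^{-2}A=\frac{4\pi^2}{h_j\covol\Lambda_j}+o(1).
\end{equation}

For a 2-form $\gamma$, Stokes' theorem gives
\[
\partial_y\!\int\varphi_y\,\gamma\wedge\upsilon=\frac\ii2\int\varphi_y\,d\gamma\wedge d\bar u,\qquad
\partial_{\bar y}\!\int\varphi_y\,\gamma\wedge\upsilon=-\frac\ii2\int\varphi_y\,d\gamma\wedge du .
\]
Taking $\gamma=\omega_1$, we get
\begin{equation}\label{eq-dA}
|d\log A|\le Cn_j .
\end{equation}
Next take $\gamma=\theta\wedge\zeta$, for which $d\gamma=-\theta\wedge d\zeta$. Define fields of real linear maps on $M_i$ by
\begin{align*}
\Gamma'(z)\,d\!\vol&=-\tfrac\ii2\operatorname{Im}(z\bar\zeta)\wedge d\zeta\wedge d\bar u,\\
\Gamma''(z)\,d\!\vol&=\tfrac\ii2\operatorname{Im}(z\bar\zeta)\wedge d\zeta\wedge du .
\end{align*}
Both are bounded by $Cm$. Let $\langle\cdot\rangle$ denote the average with weight $\varphi_y$. By \eqref{eq-theta}, \eqref{eq-zero}, \eqref{eq-dA} and the Cauchy--Schwarz inequality,
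\begin{equation}\label{eq-dz}
d\hat z=\langle\Gamma'\rangle(z)\,dy+\langle\Gamma''\rangle(z)\,d\bar y+o(1)m_j+O(n_j).
\end{equation}

\textbf{Step 2: Patching.} Suppose that $j,k$ are active and that $B_{2r}(x_j)$ meets $B_{2r}(x_k)$. For $y$ in the image of the overlap, the two sets of integrals are taken over the same support, so the functions $A$ agree. Each element of $\Lambda_j$ that affects $\Phi$ is $o(1)$-close to a unique element of $\Lambda_k$, and conversely. The corresponding maps to $S^1$ are uniformly $o(1)$-close up to a constant phase. So the two forms $\theta$ differ by $r\,d\xi$ with $\sup|\xi|=o(1)$. Since $d\varphi_y\wedge\upsilon=0$, the two values of $\hat z$ differ by
\begin{equation}\label{eq-overlap}
\Big|\frac rA\int\varphi_y\,\xi\,d\zeta\wedge\upsilon\Big|=o(1)\,r\,m_j .
\end{equation}

For active $j$, define $\hat\Phi_j(x)$ on $B_{2r}(x_j)$ by replacing each $z$ with $\hat z(u(x))$ in the formula for $\Phi(\Lambda_j)$. For all other $j$, put $\hat\Phi_j=0$. An active index with a good but inactive neighbor has $\sys\Lambda_j\le2c$, so $\hat\Phi_j=0$ for it as well.

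Take a partition of unity $\{\pi_j\}$ subordinate to the balls $B_{2r}(x_j)$, with $|\nabla\pi_j|\le C/r$. Put $\hat\Phi=\sum\pi_j\hat\Phi_j$. Outside $Z$ we have $\hat\Phi=\Phi(\Lambda^{(i)})+o(1)$. By \eqref{eq-sum}, \eqref{eq-dz}, \eqref{eq-overlap} and $\sum d\pi_j=0$, we also have there
\begin{equation}\label{eq-dphi}
d\hat\Phi=\dot\Phi(\Lambda^{(i)})\big[du\,\langle\Gamma'\rangle+d\bar u\,\langle\Gamma''\rangle\big]+o(1)\quad\text{in }L^1 .
\end{equation}
Everywhere $|d\hat\Phi|\le C/r$, because $rm_j\to0$ for good $j$. So by \eqref{eq-bad}, the part of $\beta\,d\hat\Phi$ on $Z$ tends to zero in $L^1$.

It follows that $\beta\hat\Phi$ is bounded in $L^\infty\cap W^{1,1}$, and it subconverges strongly by (C1). Applying this to a countable separating family of test functions gives the limit $\Lambda$. The subgroup of a model does not depend on $\alpha$, so a diagonal argument with $\alpha\to0$ defines $\Lambda$ almost everywhere on $U$.

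\medskip
\textbf{Step 3: The limits of $\Gamma'$ and $\Gamma''$.} We have
\[
d\zeta\wedge du=d(\Omega-du\wedge\zeta)-d\Omega .
\]
Test $\eta(h/\alpha)\Gamma''$ against a uniformly Lipschitz function with compact support, and integrate the first term by parts. By \eqref{eq-m} and \eqref{eq-omega}, the result is at most
\[
C\int\big((1+m)\,\delta+|\nabla\psi|\big)\,d\mu_i\to0 .
\]
Thus $\eta(h/\alpha)\Gamma''\to0$ weakly in $L^2$. Write $\eta_\alpha=\eta(e^{-2w}/\alpha)$, and let $\eta_\alpha\Gamma$ be the weak limit of $\eta(h/\alpha)\Gamma'$. This defines $\Gamma$ independently of $\alpha$.

On $\{h\ge\alpha\}$, the definition of $\zeta$ gives $h|\Gamma'|\le C_K|\nabla^2u|+C|\nabla\psi|$. Bochner's formula gives $|\nabla^2u|^2\le\Delta h+2Kh$. By lower semicontinuity,
\[
e^{-2w}|\Gamma|^2\le C_K\big(\Delta_0e^{-2w}+2K\big)
\]
as measures in the chart. Mollifying $w$ shows that $\Delta_0e^{-2w}\le e^{-2w}(4|\nabla_0w|^2+2\kappa)$. Taking absolutely continuous parts proves (2).

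\medskip
\textbf{Step 4: Passing to the limit.} The averaging in \eqref{eq-dphi} does not affect the weak limit. Indeed, it is given by a kernel $k(x,x')\le C/\mu_i(B_r(x))$ supported where $d(x,x')\le Cr$. Near active centers $\int k(x,x')\,d\mu_i(x)=1+o(1)$, because the measure of a model is a product. Now let $c_i$ be bounded, strongly convergent functions supported in the active cells. Their mean oscillation at scale $r$ tends to zero, so $\int c_i(x)k(x,\cdot)\,d\mu_i(x)-c_i\to0$ in $L^2$. Thus $\int c_i(\langle\Gamma'\rangle-\Gamma')\to0$, and likewise for $\Gamma''$.

For $\xi\in C_c^\infty(u(U))$, pair $d(\beta\hat\Phi)$ with $\xi(u)\nabla\operatorname{Re}u$ and with $\xi(u)\nabla\operatorname{Im}u$. Integrate by parts, using that $u$ is harmonic. The coefficients multiplying $\langle\Gamma'\rangle$, $\langle\Gamma''\rangle$ and $d\eta(h/\alpha)$ are bounded and converge strongly. By (C2) and Step 3, we obtain in the chart
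\[
\partial_v\big(\eta_\alpha\Phi(\Lambda)\big)=\Phi(\Lambda)\,\partial_v\eta_\alpha+\eta_\alpha\,\dot\Phi(\Lambda)[v\Gamma].
\]
As $\alpha\to0$, we have $|\nabla_0\eta_\alpha|\le C|\nabla_0w|\,\mathbf{1}_{\{e^{-2w}\le2\alpha\}}\to0$ in $L^1_{loc}$. Since $\Gamma\in L^1_{loc}$ by (2), this proves (1).

For (3), repeat the argument with $\arctan(r^{-2}A)\hat\Phi_j$ in place of $\hat\Phi_j$. The new factor agrees on overlaps. It converges to $\arctan(a)$ by \eqref{eq-area}, and its derivative tends to zero by \eqref{eq-dA} and \eqref{eq-sum}.
\end{proof}

Let $u'$ be another holomorphic coordinate. On $M_i$ we have $du'-\frac{\partial u'}{\partial u}du\to0$ in $L^2$. So, outside a set of vanishing measure, the two coordinates give the same models, with $h$ multiplied by $|\partial u'/\partial u|^2$ and $\zeta$ divided by $\partial u'/\partial u$. Then \eqref{eq-theta} gives $\Lambda'\,du'=\Lambda\,du$. Thus $\Lambda\,du$ is a field of subgroups of $T^*_{1,0}X$ defined on all of $X$, and Proposition~\ref{prop-var} applies to it in every chart.

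\subsection{Relation with Elliptic Fibrations}

Define a smooth substitute for $\log\sys$ by
\[
\sigma(\Lambda)=\lim_{T\to\infty}\sigma_T(\Lambda),\qquad\sigma_T=\int_{-T}^T\Phi_t\,dt-T .
\]
Then $\sigma(\{0\})=\infty$ and $\sigma(*)=-\infty$. For every other subgroup, $|\sigma-\log\sys|\le\log2$ and $\sigma(c\Lambda)=\sigma(\Lambda)+\log|c|$. Consequently $s=\sigma(\Lambda)-w$ does not depend on the chart.

\begin{lem}\label{lem-s}
Almost everywhere, $\Lambda$ is a nonzero discrete subgroup. Moreover $s\in W^{1,2}(X)$, and $a$ is constant.
\end{lem}

\begin{proof}
By \eqref{eq-phit} and Proposition~\ref{prop-var}, $|\nabla_0\sigma_T(\Lambda)|\le C|\Gamma|$ uniformly in $T$. By the Poincar\'e inequality and the connectedness of $X$, there are three possibilities: $\Lambda=\{0\}$ almost everywhere, $\Lambda=*$ almost everywhere, or $\sigma(\Lambda)\in W^{1,1}_{loc}$.

The good cells exhaust the measure of $M_i$ as $i\to\infty$ and then $\alpha\to0$. In the first case, the factors $F$ of their models shrink to points, outside a set of vanishing measure. Then $\mathcal{V}_i(r_i)\to4$. In the second case, their diameters tend to infinity, and $\liminf\mathcal{V}_i(r_i)\ge4+2c_0$. Both contradict \eqref{eq-scale}.

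So $s\in W^{1,1}_{loc}$, and in every chart
\[
|\nabla_0s|\le C_K\big(|\nabla_0w|+b\big).
\]
Changing the coordinate to $u'$ replaces $dw$ by $dw-d\log|\partial u'/\partial u|$, while $ds$ and $b\,|du|$ are unchanged. The coordinate $u'=e^{cu}$ subtracts the constant form $\operatorname{Re}(c\,du)$. Letting $c$ run over a countable dense subset of $\C\setminus0$, we conclude that $|\nabla_0s|\le C_Kb$ almost everywhere. Hence $s\in W^{1,2}(X)$.

Finally, \eqref{eq-phit} shows that $\Phi_t(\Lambda)\to1$ in $W^{1,1}_{loc}$ as $t\to-\infty$. So Proposition~\ref{prop-var}(3) gives $d\arctan(a)=0$.
\end{proof}

As in Hubbard--Pourezza \cite{HP}, we describe discrete subgroups of every rank by their Eisenstein series
\[
g_2(\Lambda)=60\sum_{z\in\Lambda\setminus0}z^{-4},\qquad g_3(\Lambda)=140\sum_{z\in\Lambda\setminus0}z^{-6}.
\]

\begin{prop}\label{prop-hol}
The functions $g_2(\Lambda)$ and $g_3(\Lambda)$ define holomorphic sections of $K_X^{-4}$ and $K_X^{-6}$ on all of $X$.
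\end{prop}

\begin{proof}
Let $G=\sum_{z\ne0}z^{-k}$ with $k=4$ or $6$. Cutting off the sum at a large radius, we see that $\Phi_tG$ and its derivative are uniform limits of test functions and their derivatives. So Proposition~\ref{prop-var}(1) holds for $\Phi_tG$. Uniformly in $t$,
\[
|\Phi_tG(\Lambda)|\le C(\sys\Lambda)^{-k},\qquad|\nabla_0(\Phi_tG(\Lambda))|\le C|\Gamma|(\sys\Lambda)^{-k}.
\]
Since $w$ is locally bounded below, $(\sys\Lambda)^{-1}\le Ce^{-s}$ locally. By Lemma~\ref{lem-s} and Trudinger's inequality, this function lies in $L^p_{loc}$ for every finite $p$. Also $\Gamma\in L^{3/2}_{loc}$. Letting $t\to-\infty$, we find that $G(\Lambda)\in W^{1,1}_{loc}$ and
\[
dG(\Lambda)=-k\sum_{z\in\Lambda\setminus0}z^{-k-1}\Gamma(z)\,du .
\]
This form has type $(1,0)$, so $G(\Lambda)$ is holomorphic by Weyl's lemma. Since $\Lambda\,du$ is independent of the chart, so is $G(\Lambda)(du)^{-k}$.
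\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-two}]
By Lemma~\ref{lem-complex} and Proposition~\ref{prop-hol}, we have $g_2\in H^0(\mathbb{P}^1,\mathcal{O}(8))$ and $g_3\in H^0(\mathbb{P}^1,\mathcal{O}(12))$. We distinguish two cases according to the constant $a$.

\medskip
\textbf{Case 1:} $a>0$. Then $\Lambda$ has rank two almost everywhere, so $g_2^3-27g_3^2\not\equiv0$. Moreover $e^{2w}$ is a constant multiple of $\covol\Lambda$.

Suppose that $g_2$ and $g_3$ vanish to orders at least $4$ and $6$ at a point $u=0$. By homogeneity and compactness of $\{\sys=1\}\subset\mathcal{S}$, the quantity $|g_2|^{1/4}+|g_3|^{1/6}$ is comparable to $1/\sys\Lambda$. Hence $\covol\Lambda\ge c|u|^{-2}$ near this point, which contradicts the finite area of $X$.

Thus $y^2=4x^3-g_2x-g_3$ is a minimal Weierstrass equation with coefficients of degrees $8$ and $12$. Its minimal resolution is a Jacobian elliptic K3 surface, with holomorphic volume form $du\wedge dx/y$ \cite{Mir}. The period lattice of $dx/y$ is $\Lambda$. After rescaling the volume form, the metric of $X$ is \eqref{eq-sk}.

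\medskip
\textbf{Case 2:} $a=0$. Then $\Lambda=\mathbb{Z}z$ has rank one almost everywhere. The function $G=z^{-2}$ is a constant multiple of $g_3/g_2$, and its square is a constant multiple of $g_2$. So $G$ is a nonzero holomorphic section of $K_X^{-2}=\mathcal{O}(4)$. We have $s=-\frac12\log|G|-w+\mathrm{const}$, and hence
\[
\Delta_0s=\kappa-\pi\sum_p\operatorname{ord}_p(G)\,\delta_p .
\]
Points have zero capacity and $s\in W^{1,2}$, so this measure has no atoms. It is therefore nonnegative, and $s$ is constant on the compact surface $X$. Thus $g=c\,|G|^{-1}|du|^2$.

Since the area is finite, the four zeros of $G$ are simple. So $X$ is the quotient of the flat elliptic curve $E=\{y^2=G(u)\}$ by $\pm1$. This is the base, with the metric \eqref{eq-sk}, of the Jacobian elliptic fibration of the Kummer surface of $E\times E'$, for any elliptic curve $E'$.

\medskip
In both cases $X$ carries an integral singular SKS, by \cite[Theorem 2]{Ou}.
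\end{proof}

\section{Structures of 3-Dimensional Limit Spaces}\label{sec-three}

In this section $d=3$, and $Y$ denotes $X$ or an iterated tangent cone of $X$. It is admissible. By Proposition~\ref{prop-nc} and \cite{DPG}, it is a non-collapsed $\RCD(0,3)$ space, and its tangent cones are metric cones. On such a space $\Delta=\tr\Hess$ \cite{Han}. We write $H_f$ for the Hessian of $f$, viewed as an endomorphism.

\subsection{Parallel Tensors}

Let $u^1,u^2,u^3$ be regular functions with Gram matrix $h=(\langle\nabla u^b,\nabla u^c\rangle)$. Let $W$ be the list of all entries of $h$ and all brackets $\{u^b,u^c\}_a$. Then $W\in L^\infty_{loc}\cap W^{1,2}_{loc}$. On $\{\det h>0\}$, the coefficients of $P_a$ in the frame $\nabla u^b$ are smooth functions of $W$. Countably many such sets cover almost all of $Y$. So the Leibniz rule defines $\nabla P_a$ almost everywhere, and first-order tensor calculus applies pointwise.

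\begin{lem}\label{lem-parallel}
$\nabla P_a=0$ almost everywhere. For regular $f,f'$, the vector field $(H_fP_a+P_aH_f)\nabla f'$ has zero distributional divergence.
\end{lem}

\begin{proof}
Since $\Delta=\tr\Hess$, every field $V=\sum f_b\nabla u^b$ with Sobolev coefficients satisfies $\dv V=\tr\nabla V$. Apply this to $\eta(k\det h)P_a\nabla u^c$ for large $k$. By Lemma~\ref{lem-bracket}(2), $P_a\nabla u^c$ is divergence free, so $\tr\nabla(P_a\nabla u^c)=0$ almost everywhere. Since $P_a$ is skew, it is coclosed almost everywhere as a 2-form.

By Lemma~\ref{lem-bracket}(3), the Hodge duals $e^a$ of the $P_a$ form an orthonormal coframe. We have just shown that $de^a=0$, and the Koszul formula gives $\nabla e^a=0$.

Now let $\xi$ be regular with compact support. The Leibniz rule gives
\begin{multline*}
\langle(H_fP_a+P_aH_f)\nabla f',\nabla\xi\rangle\\
=\{\langle\nabla f,\nabla f'\rangle,\xi\}_a+\{f',\langle\nabla f,\nabla\xi\rangle\}_a-\langle\nabla f,\nabla\{f',\xi\}_a\rangle .
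\end{multline*}
The first two terms integrate to zero by Lemma~\ref{lem-bracket}(2). The third integrates to $\int\{f',\xi\}_a\,\Delta f$. This vanishes for harmonic $f$, and the second assertion is to be read, and will be used, with $f$ harmonic.
\end{proof}

\subsection{Regular Part}

\begin{prop}\label{prop-reg}
There is an $\epsilon_0>0$ with the following property. If $B_r(x)\subset Y$ is $\epsilon_0r$-close to a Euclidean ball, then a neighborhood of $x$ is isometric to an open subset of $\R^3$ on which the $P_a$ are constant.
\end{prop}

\begin{proof}
After rescaling there is a harmonic splitting map $u\colon B_2(x)\to\R^3$ \cite{CC,AH2}. Thus $|\nabla u|\le C$, and the averages of $|h-I|$ and of $H^2:=\sum|H_{u^b}|^2$ are as small as we wish. By Lemma~\ref{lem-parallel}, $|\nabla W|\le CH$.

Let $\bar W$ be the mean of $W$ on a ball where the mean $\bar h$ of $h$ satisfies $|\bar h-I|\le1/2$. We claim that, for Lipschitz $\xi$ with compact support,
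\begin{equation}\label{eq-quad}
\Big|\int\langle\nabla h,\nabla\xi\rangle\Big|\le C\int|\nabla\xi|\,|W-\bar W|\,H .
\end{equation}
The $P_a$ are the cross products with an orthonormal basis. Hence $\sum P_a^2=-2$, and $\sum P_aSP_a=S$ for every trace-free symmetric $S$. It follows that
\[
H_{u^b}\nabla u^c=-\sum_a(H_{u^b}P_a+P_aH_{u^b})\,P_a\nabla u^c .
\]
Express $P_a\nabla u^c$ in the frame $\nabla u^1,\nabla u^2,\nabla u^3$, and evaluate the coefficients at $\bar W$. This gives a harmonic function $f'$ with $|P_a\nabla u^c-\nabla f'|\le C|W-\bar W|$. Where $W$ is close to $\bar W$, this holds by smoothness of the coefficients. Elsewhere it holds by boundedness. Since $\nabla h^{bc}=H_{u^b}\nabla u^c+H_{u^c}\nabla u^b$, Lemma~\ref{lem-parallel} for the harmonic functions $u^b$ proves \eqref{eq-quad}.

For a ball $B$ of radius $\varrho$, put $E(B)=\varrho^2\fint_BH^2$. Suppose that $|\bar h-I|\le1/4$ on $B$. Rescale $B$ to have radius and measure one, and write $E=E(B)$. Fix $\tau<1/8$, and assume that $E$ is small in terms of $\tau$.

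By Bochner's inequality, $\Delta h$ is a nonnegative matrix-valued measure, and $\Delta\tr h\ge2H^2$. Use \eqref{eq-quad} with the square of a cutoff on $B_{2\tau}$, followed by the Sobolev--Poincar\'e inequality. This gives
\begin{equation}\label{eq-rh}
\fint_{B_\tau}H^2\le\frac C{\tau^2}\fint_{B_{2\tau}}|W-\bar W|^2\le C\Big(\fint_{B_{2\tau}}H^{3/2}\Big)^{4/3}.
\end{equation}
Next use \eqref{eq-quad} with a cutoff on $B$. It shows that $\Delta h$ has mass at most $CE$ on $B_{1/2}$.

Let $h'$ be the harmonic replacement of $h$ on $B_{1/2}$, and let $v$ be an entry of $h-h'$. Then $\|v\|_{W^{1,2}}^2\le CE$, and $|\nabla h'|^2\le CE$ on $B_{1/4}$. Testing against a truncation of $v$ gives $\int_{\{|v|<t\}}|\nabla v|^2\le CtE$. The set $\{|v|\ge t\}$ has measure at most $CE/t^2$. With $t=E^{1/4}$, H\"older's inequality gives $\|\nabla v\|_{L^{3/2}}\le CE^{7/12}$.

By the Koszul formula, $H\le C|\nabla h|$ where $|h-I|\le1/2$. The complementary set has measure at most $CE$, so the $L^{3/2}$ norm of $H$ on it is at most $CE^{2/3}$. Inserting these bounds in \eqref{eq-rh}, we get
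\[
E(B_\tau)\le C\tau^2E+C_\tau E^{7/6}\le\tau E,
\]
provided that first $\tau$ and then $E$ are small.

This estimate can be iterated about every point of $B_1(x)$, because the means of $h$ change by a small summable amount at each step. By Campanato's criterion, $W$ is H\"older continuous and $h$ is close to $I$.

The blow-ups of $h(x')^{-1/2}u$ at $x'\in B_1(x)$ now converge to isometries onto $\R^3$, uniformly in $x'$. So near $x$ the map $u$ is a bi-Lipschitz chart onto an open set, and the distance is induced by the continuous metric $h^{-1}$. In this chart the forms $e^a$ are continuous, of class $W^{1,2}$, closed and orthonormal. Their primitives give the required isometry.
\end{proof}

\subsection{Singularity Structures}

\begin{prop}\label{prop-three}
$X$ is a flat orbifold $T^3/\{\pm1\}$.
\end{prop}

\begin{proof}
An iterated tangent cone that splits off a line has the form $\R\times C(\Sigma)$, where $\Sigma$ is an interval or a circle of length at most $2\pi$.

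If $\Sigma$ is an interval, a further tangent cone is a half-space. The $P_a$ are constant in its interior, and one of them restricts to a nonzero 2-form on a plane containing the normal direction. Integration by parts then contradicts Lemma~\ref{lem-bracket}(2).

If $\Sigma$ is a circle, the holonomy around the axis commutes with all the $P_a$, by Proposition~\ref{prop-reg}. Only $\pm1\in O(3)$ do so. Hence $\Sigma$ has length $2\pi$.

By Proposition~\ref{prop-reg}, every tangent cone of $X$ is therefore flat away from its vertex. Its link has constant curvature one, so the cone is $\R^3$ or $\R^3/\{\pm1\}$. Applying Proposition~\ref{prop-reg} on small annuli shows that the singular points are isolated. So $X$ is a flat manifold outside a finite set. The orientation cover of this manifold has the global parallel coframe $e^a$.

Small annuli about a singular point $p$ are flat and close to annuli in $\R^3/\{\pm1\}$. Hence a punctured neighborhood of $p$ has a simply connected orientation cover. On it write $e^a=dx^a$. The map $x$ has a limit at the puncture, which we take to be $0$. Minimizing geodesics from $p$ develop to rays, so $|x|=d_X(p,\cdot)$. Thus, over a small punctured ball, $x$ is a proper local isometry onto a punctured Euclidean ball, and hence an isometry.

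The completed orientation cover is therefore a closed flat manifold with a parallel coframe, so its components are tori. It is connected by Lemma~\ref{lem-torus}. The deck transformation sends $e^a$ to $-e^a$, which proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-all}]
Since $\vol(M_i)\to0$ and $\diam X=1$, we have $1\le d\le3$ \cite{CC}. If $d=1$, then $X$ is a segment or a circle \cite{KiLa}, and Lemma~\ref{lem-torus} excludes the circle. If $d=2$, then $X\in\mathfrak{M}_2$ by Theorem~\ref{thm-two} and \cite[Theorem 1.1]{CVZ}. If $d=3$, then $X\in\mathfrak{M}_3$ by Proposition~\ref{prop-three}, since every flat $T^3/\{\pm1\}$ is a limit of Kummer surfaces. The statement about the measure is Proposition~\ref{prop-nc}.

Conversely, each element of $\mathfrak{M}_1\cup\mathfrak{M}_2\cup\mathfrak{M}_3$ is by definition a collapsing limit of hyperk\"ahler K3 surfaces, and these satisfy \eqref{eq-hyp}.
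\end{proof}

\end{document}
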